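\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cS}{\mathcal S}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title[Unconditional Maxwellian lower bound]{Unconditional Maxwellian lower bound for renormalized solutions to the Boltzmann equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
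We prove that every renormalized solution to the full Boltzmann equation with positive total mass and bounded total mass, energy and entropy acquires a Maxwellian lower bound as soon as $t>0$. No regularity and no bound on the local hydrodynamic quantities is assumed. The result covers hard and soft potentials, with and without angular cutoff, in the torus or in any bounded Lipschitz domain, whatever the boundary condition. The bound reads $\|M_{t,x}/f(t,x,\cdot)\|_{L^p_v}\le1$, where $p<1$ and $M_{t,x}$ is a Maxwellian whose parameters are controlled in measure by explicit constants. The vacuum is filled at the rate $\exp(-Ct^{-2}|\log t|)$, and this rate is sharp. We also show that the classical pointwise bound is false in this generality. We construct a hard sphere solution which starts above a Maxwellian, has local mass and energy in every $L^q_x$ with $q<\infty$, and has zero essential infimum on every open subset of the phase space for all $0<t\le1$.
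\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We consider a rarefied gas in a domain $\Omega$, which is either the torus $\T^d$ or a bounded connected open subset of $\R^d$ with Lipschitz boundary, $d\ge2$. Its distribution $f(t,x,v)\ge0$ obeys the Boltzmann equation
\begin{equation}\label{BE}
\partial_tf+v\cdot\nabla_xf=Q(f,f)=\int_{\R^d\times\mathbb S^{d-1}}B\,(f'f'_*-ff_*)\,dv_*\,d\sigma .
\end{equation}
As usual $f_*$, $f'$, $f'_*$ stand for $f$ evaluated at $v_*$, $v'$, $v'_*$, with
\[
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad v'_*=\frac{v+v_*}2-\frac{|v-v_*|}2\sigma,\qquad \cos\theta=\frac{v-v_*}{|v-v_*|}\cdot\sigma .
\]
The collision kernel is
\begin{equation}\label{B1}
B=|v-v_*|^\gamma\, b(\cos\theta),\qquad -d<\gamma\le1 .
\end{equation}
The symmetry $\sigma\mapsto-\sigma$ allows us to take $b\ge0$ supported in $0\le\theta\le\pi/2$. We assume that, for some $b_0>0$ and some $\nu\in[0,2)$ with $\gamma+\nu<2$,
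\begin{equation}\label{B2}
b\ge b_0\ \text{ for }\ \frac\pi4\le\theta\le\frac\pi2,\qquad b_1:=\int_{\mathbb S^{d-1}}b(\cos\theta)\,\theta^\nu\,d\sigma<\infty .
\end{equation}
The value $\nu=0$ is Grad's angular cutoff. In dimension three, \eqref{B1}--\eqref{B2} include hard spheres and all inverse power forces $r^{-s}$, $s>2$, without truncation.

\subsection{Motivations and earlier results}

A Maxwellian lower bound measures how collisions fill the vacuum and populate high velocities. It is also an input of the entropy methods for the trend to equilibrium, from Desvillettes and Villani \cite{DV} to the recent low regularity theory of Lee \cite{Lee}.

For the homogeneous equation the subject starts with Carleman \cite{Ca}, and the Maxwellian bound is due to Pulvirenti and Wennberg \cite{PW}. Mouhot \cite{Mo} treated the full equation in the torus. Briant allowed initial vacuum and boundaries, first with specular reflection \cite{Br1} and then with Maxwellian diffusion \cite{Br2}; the latter article is our starting point. Su \cite{Su} considered non-convex domains. Without cutoff, the Gaussian decay was reached by Imbert, Mouhot and Silvestre \cite{IMS}, and Henderson, Snelson and Tarfulea \cite{HST} obtained it in the presence of vacuum.

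All these results on the full equation are conditional. They require an \emph{a priori} bound of the type
\begin{equation}\label{cond}
\sup_{t,x}\int_{\R^d}(1+|v|^2)f(t,x,v)\,dv<\infty ,
\end{equation}
together with an $L^\infty_{t,x}L^p_v$ bound for sufficiently soft potentials. Proving \eqref{cond} for large data is a major open problem, and for very hard potentials it can fail in finite time \cite{JSWZZ}. The solutions known to exist globally for arbitrary data are the renormalized solutions of DiPerna and Lions \cite{DL1,DL2}, of Mischler \cite{Mi} in bounded domains, and of Alexandre and Villani \cite{AV} without cutoff. For them one controls only the total mass, energy and entropy. As far as we know, the lower bounds available in this class are limited to qualitative positivity statements for cutoff kernels (see \cite{DL2,Li}).

This article removes \eqref{cond}. Theorem \ref{th:main} is a Maxwellian lower bound for all these solutions, with constants depending only on the physical bounds. It is stated in an integral form, and Theorem \ref{th:opt} shows that the pointwise form is false, even if the supremum over $x$ in \eqref{cond} is only weakened to all finite $L^q_x$ norms.

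\subsection{Strategy of the proof}

The classical proofs alternate two operations. The gain operator enlarges a ball of velocities on which $f$ is bounded below. Duhamel's formula, or a barrier, then transfers this information to $f$ slightly later. There are infinitely many transfers and each costs an exponential of the collision frequency, which is why \eqref{cond} is needed.

We separate the two operations. The renormalization $f/(f+\eps)$ shows that the integral of the gain term over $\{f\le\eps\}$ is $O(\eps)$. This is a rescaled version of the DiPerna--Lions bound on $Q^+/(1+f)$, and it uses only the total mass and energy. So at almost every $(t,x)$, the function $f$ is not much smaller than its own gain term, except on a very small set of velocities. The iteration of Carleman, Pulvirenti and Wennberg tolerates such holes, and we run all of it \emph{with $(t,x)$ frozen}.

Transport is then needed only finitely many times. Its task is to bring to $(t,x)$ a set of velocities of positive measure on which $f$ is not too small. For this we use a truncated logarithm of $f$, in the spirit of Moser \cite{Mos}, which is almost monotone along free trajectories in a weak sense. Without cutoff it can be tested only against smooth functions, whereas the set where $f$ is known to be large is merely measurable. A velocity averaging lemma bridges this gap. The trajectories we use never touch $\partial\Omega$, so the boundary condition plays no role.

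\subsection{Organisation of the article}

Section \ref{sec:results} defines the solutions and states the results. Section \ref{sec:velocity} carries out the spreading in velocity. Section \ref{sec:space} deals with transport and proves the main theorem. Section \ref{sec:cutoff} refines it for cutoff kernels, and Section \ref{sec:opt} contains the two examples which show its optimality.

\section{Main results}\label{sec:results}

\subsection{Notations and notion of solution}

We write $\jb v=(1+|v|^2)^{1/2}$, $B_R=B(0,R)$ and $\cT=\partial_t+v\cdot\nabla_x$. Integrals without a domain are taken over all variables. For cutoff kernels $Q(f,f)=Q^+(f,f)-f\cL[f]$, where $\cL[f]=\|b\|_{L^1(\mathbb S^{d-1})}\,|\cdot|^\gamma*f$.

A function $\beta\in C^2([0,\infty))$ is \emph{admissible} if
\[
\beta(0)=0,\qquad \beta\le1,\qquad 0<\dot\beta(z)\le \frac C{1+z},\qquad \ddot\beta<0 ,
\]
where dots denote derivatives. By concavity $0\le z\dot\beta(z)\le\beta(z)$ and
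\[
\Gamma(z,z'):=\beta(z)+\dot\beta(z)(z'-z)-\beta(z')\ge0 .
\]
The cancellation lemma \cite{ADVW} states that $\int B(f'_*-f_*)\,dv_*d\sigma=S[f]$, with
\[
S[f]=\Big(\int_{\mathbb S^{d-1}}b(\cos\theta)\big[\cos^{-d-\gamma}(\theta/2)-1\big]d\sigma\Big)\,|\cdot|^\gamma*f .
\]

\begin{defi}\label{def}
A function $f\ge0$ in $L^\infty\big((0,T);L^1(\Omega\times\R^d,\jb v^2dx\,dv)\big)$ is a \emph{renormalized supersolution} if, for all admissible $\beta$ and all $0\le\varphi\in C_c^\infty((0,T)\times\Omega\times\R^d)$,
\begin{equation}\label{ren}
\begin{split}
-\int\beta(f)\,\cT\varphi\ \ge\ &\int\big(f\dot\beta(f)-\beta(f)\big)S[f]\,\varphi
+\int\beta(f)f_*\Big(\int B(\varphi'-\varphi)\,d\sigma\Big)\\
&+\int Bf'_*\,\Gamma(f,f')\,\varphi .
\end{split}
\end{equation}
In the second term on the right, one first averages over the directions $\sigma$ with a given angle $\theta$.
\end{defi}

The right-hand side of \eqref{ren} is the expression of $\int\dot\beta(f)Q(f,f)\varphi$ given in \cite{AV}. Thus the solutions with defect measure of \cite{AV} satisfy Definition \ref{def}, and so do the solutions of \cite{DL1,Mi}.

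Our only hypothesis is that, for some $K\ge1$ and almost every $t\in(0,T)$, $T\in(0,\infty]$,
\begin{equation}\label{phys}
\int_{\Omega\times\R^d}f\,dx\,dv\ge\frac1K,\qquad \int_{\Omega\times\R^d}f\,\big(\jb v^2+\log^+f\big)\,dx\,dv\le K .
\end{equation}
In the torus, this follows from the conservation of mass and the energy and entropy inequalities. In the setting of \cite{Br2}, namely Maxwellian diffusion at constant temperature, it follows from the conservation of mass and the bound on the entropy relative to the wall Maxwellian \cite{Mi}. In both cases $T=\infty$, and $K$ depends only on the initial datum, $\Omega$ and the wall temperature.

We fix $p\in(0,1)$ once and for all, and set
\begin{equation}\label{exponents}
\kappa=\min(2,2-\gamma),\qquad \alpha=1-\frac\nu\kappa\in(0,1],\qquad a=\frac\alpha{15} .
\end{equation}
Finally, with $\bar t=\min(t,1)$, let
\[
w(t,v)=\log\Big(\frac2{\bar t}\Big)\Big(\frac1{\bar t^{\,2}}+|v|^2\Big).
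\]

\subsection{Unconditional lower bound, with or without cutoff}

\begin{theorem}\label{th:main}
Assume \eqref{B1}--\eqref{B2}, and let $f$ be a renormalized supersolution satisfying \eqref{phys}. There is a measurable function $\Lambda:(0,T)\times\Omega\to[1,\infty]$ such that, for almost every $(t,x)$,
\begin{equation}\label{LB}
\int_{\R^d}\bigg(\frac{e^{-\Lambda(t,x)\,w(t,v)}}{f(t,x,v)}\bigg)^{p}dv\le1 ,
\end{equation}
and such that, for all $t_1\in(0,T)$ and $\lambda\ge1$, with $\tau=\min(t_1,1)$,
\begin{equation}\label{tail}
\big|\{(t,x):\ t_1<t<\min(t_1+\tau,T),\ \Lambda(t,x)>\lambda\}\big|\le C\,\tau\,\lambda^{-a}.
\end{equation}
The constant $C$ is constructive and depends only on $d,\gamma,\nu,b_0,b_1,p,\Omega$ and $K$.
\end{theorem}

In particular $\Lambda$ is finite and $f$ is positive almost everywhere. The classical statement would be \eqref{LB} with an $L^\infty_v$ norm and a constant $\Lambda$. By Markov's inequality, \eqref{LB} implies that for every $\delta\in(0,1)$
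\[
f(t,x,v)\ge\delta\,e^{-2\Lambda w(t,v)}\quad\text{outside a set $E$ of velocities with}\quad\int_Ee^{p\Lambda w}\,dv\le\delta^p .
\]
The exceptional set is therefore itself of Gaussian smallness at high velocities. The estimate is uniform for $t\ge1$. It is also local: it applies to a solution in the whole space, on any ball and time interval where \eqref{phys} holds.

\subsection{Refinements for cutoff collision kernels}

\begin{theorem}\label{th:cutoff}
In the setting of Theorem \ref{th:main}, suppose that $\nu=0$.
\begin{enumerate}
\item[(i)] Let $q=1$ or, if $\gamma\ge0$, let $1\le q<d/(d-1)$. Then
\[
\int_{t_1}^{\min(t_1+\tau,T)}\!\!\int_\Omega\Lambda^q\,dx\,dt\le C_q\,\tau .
\]
\item[(ii)] If $\gamma\ge0$ and $\int\jb v^\gamma f\,dv$ is bounded by $K$ in $L^\infty_tL^r_x$ for some $r>d$, then almost everywhere
\[
\int_{\R^d}f(t,x,v)\,dv\ge\exp\Big(-\frac{C_r}{\bar t^{\,2}}\log\frac2{\bar t}\Big).
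\]
\end{enumerate}
\end{theorem}

We have $\log^+(1/f)\le\Lambda w+p^{-1}(e^{-\Lambda w}/f)^p$. Hence (i) shows that the reversed relative entropy $\int M\log(M/f)\,dx\,dv$ with respect to any global Maxwellian $M$ is finite for almost every $t>0$, even if the initial datum has vacuum regions.

\subsection{Optimality}

\begin{theorem}\label{th:opt}
Consider hard spheres in $\Omega=\T^3=\R^3/\mathbb Z^3$.
\begin{enumerate}
\item[(i)] Let $0\le f_0\le1$ be continuous and supported in $B_{1/10}\times B_1$, and let $f$ be the local mild solution with Gaussian decay issued from $f_0$. There is $c>0$ such that, for all small $t>0$,
\[
f(t,x,v)\le e^{-c\,w(t,v)}\qquad\text{whenever }\operatorname{dist}(x,0)\ge1/5 .
\]
\item[(ii)] There is a DiPerna--Lions solution $f$ on $[0,1]$, satisfying \eqref{phys}, such that $f(0,x,v)\ge c\,e^{-2|v|^2}$ for some $c>0$,
\begin{equation}\label{Lq}
\sup_{0\le t\le1}\Big\|\int_{\R^3}f(t,\cdot,v)\,e^{|v|^2/2}dv\Big\|_{L^q(\T^3)}<\infty\qquad\text{for all }q<\infty ,
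\end{equation}
and $\operatorname{ess\,inf}_{O}f(t,\cdot,\cdot)=0$ for every $t\in(0,1]$ and every non-empty open set $O\subset\T^3\times\R^3$.
\end{enumerate}
\end{theorem}

By (i), the weight $w$ has the right order in $t$ and in $v$. By (ii), no pointwise lower bound survives without \eqref{cond}, and the $L^\infty_x$ norm in the conditional theorems cannot be replaced by any $L^q_x$ norm.

\begin{remark}
We do not claim that the exponent $a$, or the threshold $r>d$, is optimal. We also do not decide whether the local density of a renormalized solution can approach zero at positive times. In the example of Theorem \ref{th:opt}(ii) it does not, by Theorem \ref{th:cutoff}(ii).
\end{remark}

\section{Spreading in velocity at a fixed time and position}\label{sec:velocity}

This section concerns functions of $v$ alone. We work with the model gain operator
\[
\cG(g,h)(v)=\int k(|v-v_*|)\,\one_{\{\pi/4\le\theta\le3\pi/4\}}\,g(v'_*)h(v')\,dv_*d\sigma,\qquad k(r)=\min(r,r^{-d}).
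\]
It is symmetric in $(g,h)$, and $k(r)\le\min(1,r^\gamma)$. Hence the part of the true gain term with $\pi/4\le\theta\le\pi/2$ is at least $\frac{b_0}2\cG(f,f)$.

\subsection{Controls on the gain operator}

For fixed $(v,\sigma)$, the map $v_*\mapsto v'_*$ is injective on $\{\theta\le3\pi/4\}$, with Jacobian $2^{-d}(1+\cos\theta)$. Therefore
\begin{equation}\label{L1Linf}
\|\cG(g,h)\|_{L^\infty}\le C\|g\|_{L^1}\|h\|_{L^\infty}.
\end{equation}
The next two lemmas are versions of those of \cite{PW,Mo}. We prove them in the form we need.

\begin{lemma}[Spreading with holes]\label{lem:spread}
Given $r_0>0$, there is $c_*=c_*(d,r_0)\in(0,1)$ with the following property. If $r\ge r_0$, $0<\xi\le1/4$ and $|Z|\le c_*\xi^{2d}$, then
\[
\cG\big(\one_{B(\bar v,r)\setminus Z},\one_{B(\bar v,r)\setminus Z}\big)\ge c_*\xi^{2d}\qquad\text{on }B\big(\bar v,\sqrt2(1-\xi)r\big).
\]
\end{lemma}

\begin{proof}
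Take $\bar v=0$ and $D=\sqrt2(1-\xi)r$, and write $v=se$ with $|e|=1$, $0\le s\le D$. For $v_*=v-De$ and $\sigma\perp e$, the velocities $v',v'_*$ are $(s-D/2)e\pm D\sigma/2$. Their norm is at most $(1-\xi)r$.

If we move $v_*$ by at most $\xi r/10$ and $\sigma$ by at most $\xi/10$, we still have $v',v'_*\in B_r$, $\theta\in[\pi/4,3\pi/4]$ and $r\le|v-v_*|\le2r$. So
\[
\cG(\one_{B_r},\one_{B_r})(v)\ge c\,r^{-d}(\xi r)^d\xi^{d-1}\ge c\,\xi^{2d}.
\]
By \eqref{L1Linf} and symmetry, removing $Z$ costs at most $2C|Z|$.
\end{proof}

\begin{lemma}[First upheaval point]\label{lem:up}
Let $A\subset B_R$ with $|A|\ge\mu>0$. There are $r_0,c_0>0$, depending only on $d,R,\mu$, and $\bar v\in B_R$ such that $\cG(\cG(\one_A,\one_A),\one_A)\ge c_0$ almost everywhere on $B(\bar v,r_0)$.
\end{lemma}

\begin{proof}
By the pre-post collisional change of variables, the integral of this function against $\psi\ge0$ equals
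\begin{equation}\label{dual}
\int_{A^3}\int k(|v_1-v_2|)\,k(|\hat v-v_3|)\,\psi(\Psi)\,d\sigma\,d\sigma'\,dv_1dv_2dv_3 ,
\end{equation}
where both deviation angles are restricted to $[\pi/4,3\pi/4]$ and
\[
\hat v=\frac{v_1+v_2}2+\frac{|v_1-v_2|}2\sigma,\qquad \Psi=\frac{\hat v+v_3}2+\frac{|\hat v-v_3|}2\sigma' .
\]
Consider the configuration $v_1=v_3=e_1$, $v_2=-e_1$, $\sigma=e_2$, $\sigma'=-(e_1+e_2)/\sqrt2$. Both angles equal $\pi/2$, and $\Psi=0$. The derivatives of $\Psi$ in $\sigma'$ span $(e_1+e_2)^\perp$. The derivative in $\sigma$ in the direction $e_1$ is $(3e_1+e_2)/4$, which is not in that hyperplane. So $(\sigma,\sigma')\mapsto\Psi$ is a submersion at this point.

By the implicit function theorem there is $\eps=\eps(d)\in(0,1/10)$ with the following property. If $v_1,v_3\in B(e_1,\eps)$ and $v_2\in B(-e_1,\eps)$, then the image of the restricted measure $d\sigma d\sigma'$ under $\Psi$ dominates $\eps\one_{B_\eps}dv$. The whole construction commutes with similarities.

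Now cover $B_R$ by $N$ cubes of a grid, of diameter $\delta$. The cubes that meet $A$ in measure at least $\mu/(2N)$ contain half of $A$. They therefore contain two points $a_1,a_2\in A$ with $|a_1-a_2|\ge c_d\mu^{1/d}$. Choose $\delta=\eps c_d\mu^{1/d}/4$. In \eqref{dual}, restrict $v_1,v_3$ to the cube of $a_1$ and $v_2$ to the cube of $a_2$, and use a similarity sending $(e_1,-e_1)$ to $(a_1,a_2)$. The claim follows with $\bar v=(a_1+a_2)/2$.
\end{proof}

\subsection{From a set of positive measure to a Maxwellian}

For a measurable function $g\ge0$ on $\R^d$, define
\begin{align*}
I[g]&=\sum_{j\ge0}\frac{e^j}{(1+j)^2}\int_{\{g\le e^{-j}\}}\cG(g,g)\,e^{-|v|}\,dv,\\
\Lambda_0[g]&=\inf\Big\{\lambda\ge1:\ \int\big(e^{-\lambda\jb v^2}/g\big)^p\,dv\le1\Big\}.
\end{align*}
If $\Lambda_0[g]$ is finite, the infimum is attained, by monotone convergence.

\begin{prop}\label{prop:velocity}
Let $L\ge1$. If $I[g]\le e^L$ and $|\{v\in B_R:\ g\ge e^{-L}\}|\ge\mu$, then $\Lambda_0[g]\le CL$, where $C=C(d,p,R,\mu)$.
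\end{prop}

\begin{proof}
Put $q=\cG(g,g)$. The bound on $I[g]$ gives, for all $s\ge0$ and $\varrho>0$,
\begin{equation}\label{cheb}
\int_{B_\varrho\cap\{g\le e^{-s}\}}q\,dv\le e^{L+\varrho+1}(1+s)^2e^{-s}.
\end{equation}

\textbf{Step 1: a first ball.} Let $A=\{v\in B_R:g\ge e^{-L}\}$ and $h=\cG(\one_A,\one_A)$. Then $h\le C$, $h$ is supported in $B_{2R}$, and $h\le e^{2L}q$. Write $h=h_1+h_2$ with $h_1=h\one_{\{g\le e^{-s}\}}$. By \eqref{cheb},
\[
\|h_1\|_{L^1}\le Ce^{3L}(1+s)^2e^{-s}.
\]
Let $c_0,r_0,\bar v$ be given by Lemma \ref{lem:up}. By \eqref{L1Linf} we can choose $s=CL$ so that $\cG(h_1,\one_A)\le c_0/2$. Then $\cG(h_2,\one_A)\ge c_0/2$ on $B(\bar v,r_0)$. Since $g\ge ce^{-s}h_2$ and $g\ge e^{-L}\one_A$, we obtain $q\ge e^{-a_0}$ almost everywhere on $B(\bar v,r_0)$, with $a_0=CL$.

\textbf{Step 2: iteration.} Set $\xi_n=4^{-n-1}$ and $r_{n+1}=\sqrt2(1-\xi_n)r_n$. The sequence $r_n$ increases, and $c\,2^{n/2}\le r_n\le C2^{n/2}$. Suppose that $q\ge e^{-a_n}$ almost everywhere on $B(\bar v,r_n)$. By \eqref{cheb}, the set $Z=B(\bar v,r_n)\cap\{g\le e^{-s}\}$ satisfies
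\[
|Z|\le c_*\xi_n^{2d}\,e^{X}(1+s)^2e^{-s},\qquad X=a_n+C_1(L+2^{n/2})\ge1,
\]
for a constant $C_1$ independent of $n$ and $L$. The choice $s=X+10\sqrt X$ gives $|Z|\le c_*\xi_n^{2d}$. Lemma \ref{lem:spread} then yields $q\ge e^{-a_{n+1}}$ on $B(\bar v,r_{n+1})$, where
\[
a_{n+1}=2s+\log\frac1{c_*\xi_n^{2d}}\le2a_n+20\sqrt{a_n}+C(L+2^{n/2}).
\]
Since $\sqrt{a_n}\le2^{-n/2}a_n+2^{n/2}$, we get
\[
2^{-n-1}a_{n+1}\le(1+10\cdot2^{-n/2})\,2^{-n}a_n+CL\,2^{-n/2}.
\]
Thus $a_n\le CL2^n$ for all $n$, and so $q\ge e^{-CL\jb v^2}$ almost everywhere.

\textbf{Step 3: back to $g$.} Inserting this bound into $I[g]$ gives
\[
\int_{\{g\le e^{-j}\}}e^{-CL\jb v^2}dv\le e^L(1+j)^2e^{-j}\qquad(j\ge0).
\]
In particular $g>0$ almost everywhere. Multiply by $e^{p(j+1)}$ and sum over $j$. As $p<1$, we find $\int e^{-CL\jb v^2}g^{-p}dv\le C_pe^L$. Enlarging $C$ concludes the proof.
\end{proof}

We record two consequences of a bound $\Lambda_0[g]\le\lambda$. For every $R\ge1$,
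\begin{equation}\label{conseq}
\int_{B_R}\log\Big(1+\frac1g\Big)dv\le C_R\lambda,\qquad \cG(g,g)\ge e^{-C_R\lambda}\ \text{ on }B_R .
\end{equation}
The first follows from $\log(1+1/g)\le\lambda\jb v^2+p^{-1}(e^{-\lambda\jb v^2}/g)^p$. For the second, the set $\{v\in B_R:g\le\delta e^{-\lambda(1+R^2)}\}$ has measure at most $\delta^p$. Apply Lemma \ref{lem:spread} with $\xi=1/4$ and $\delta$ small.

\section{Spreading in space and proof of Theorem \ref{th:main}}\label{sec:space}

A solution in the torus is in particular a supersolution in the open unit cube, so we assume from now on that $\Omega\subset\R^d$. An open set $U$ is \emph{star-shaped with respect to a ball} $D\subset U$ if it contains every segment joining a point of $D$ to a point of $U$. A bounded Lipschitz domain is a finite union of such sets \cite[\S1.1.9]{Ma}.

Let $U_\delta=\{x:\operatorname{dist}(x,U^c)>\delta\}$. For $U$ bounded and star-shaped with respect to $D$, the inclusion $(1-\delta)U+\delta D\subset U$ gives $|U\setminus U_\delta|\le C\delta$. Hence also $|\Omega\setminus\Omega_\delta|\le C\delta$.

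In Sections \ref{ss:ineq}--\ref{ss:transport}, $f$ is a renormalized supersolution, and we use only the bound $\int f\jb v^2dx\,dv\le K$. We write
\[
\|\varphi\|_*=\sup_{t,x}\|\varphi(t,x,\cdot)\|_{C^2(\R^d)} .
\]

\subsection{Control of the loss term and of grazing collisions}\label{ss:ineq}

\begin{lemma}\label{lem:ineq}
Let $\beta$ be admissible, $m=\sup_zz\dot\beta(z)\le1$ and $y=1-\beta(f)$. Let $\varphi\ge0$ be a test function supported in $J\times\Omega\times B_R$, where $|J|\le2$ and $R\ge1$. Then
\begin{equation}\label{ineq}
\frac{b_0}2\int\dot\beta(f)\,\cG(f,f)\,\varphi\le\int y\,\cT\varphi+CR^{d+2}m^\alpha\|\varphi\|_* .
\end{equation}
\end{lemma}

\begin{proof}
The left-hand side of \eqref{ren} equals $\int y\cT\varphi$. We split each term on the right according to whether $\theta>\eta$ or $\theta\le\eta$, where $0<\eta\le\pi/4$. Put $\varrho=2(R+|v_*|)$ and note that
\begin{equation}\label{ball}
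\int_{B_{R+1}}|v-v_*|^\gamma dv\le CR^d\varrho^\gamma,\qquad \varrho^\gamma\le\varrho^{\gamma+\kappa}\le\varrho^2\le CR^2\jb{v_*}^2 .
\end{equation}

\emph{Angles $\theta>\eta$.} The truncated angular kernel has integral at most $b_1\eta^{-\nu}$. The first two terms converge absolutely, and the three terms add up to $\int\dot\beta(f)(Q^+_\eta(f,f)-f\cL_\eta[f])\varphi$, the index $\eta$ denoting the truncation. The gain part dominates the left-hand side of \eqref{ineq}. By \eqref{ball}, the loss part is at most $CR^{d+2}m\eta^{-\nu}\|\varphi\|_*$.

\emph{Angles $\theta\le\eta$.} The term with $\Gamma$ is non-negative. The term with $S$ is at most $CR^{d+2}\eta^{2-\nu}\|\varphi\|_*$ in absolute value. We treat the remaining term as in \cite{AV}.

Fix $v_*$ and $\theta$, and let $A(v)$ be the average of $\varphi'-\varphi$ over the directions $\sigma$ with angle $\theta$. Since $|v'-v_*|=\cos(\theta/2)|v-v_*|$, we have $A(v)=0$ unless $|v-v_*|\le\varrho$.
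\begin{itemize}
\item If $\theta\varrho\le1$, then $A$ is supported in $B_{R+1}$. The average of $v'-v$ has norm $|v-v_*|\sin^2(\theta/2)$, so Taylor's formula gives $|A|\le C\theta^2\varrho^2\|\varphi\|_*$.
\item If $\theta\varrho>1$, polar coordinates centred at $v_*$ give
\[
\int|v-v_*|^\gamma|A|\,dv\le\big(1+\cos^{-d-\gamma}(\theta/2)\big)\int|v-v_*|^\gamma\varphi\,dv .
\]
\end{itemize}
In both cases, by \eqref{ball} and $0<\kappa\le2$,
\[
\int|v-v_*|^\gamma|A|\,dv\le CR^d\varrho^\gamma(\theta\varrho)^\kappa\|\varphi\|_*\le CR^{d+2}\jb{v_*}^2\theta^\kappa\|\varphi\|_* .
\]
Integrating against $b\,f_*$, we bound this term by $CR^{d+2}\eta^{\kappa-\nu}\|\varphi\|_*$.

The total error is at most $CR^{d+2}(m\eta^{-\nu}+\eta^{\kappa-\nu})\|\varphi\|_*$. We choose $\eta=\frac\pi4m^{1/\kappa}$.
\end{proof}

\begin{cor}\label{cor:I}
For every interval $J\subset(0,T)$ with $|J|\le2$ and every $L\ge0$,
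\[
\big|\{(t,x)\in J\times\Omega:\ I[f(t,x,\cdot)]>e^L\}\big|\le Ce^{-L/2}.
\]
\end{cor}

\begin{proof}
Take $\beta(z)=z/(z+e^{-j})$, so that $\dot\beta\ge e^j/4$ on $[0,e^{-j}]$. For $\delta\le1$, take for $\varphi$ a product of three cutoff functions:
\begin{itemize}
\item one in $t$, of total variation $2$, which we let increase to $\one_J$;
\item one in $x$, equal to $1$ on $\Omega_\delta$, with gradient at most $C/\delta$;
\item one in $v$, equal to $1$ on $B_R$ and supported in $B_{2R}$.
\end{itemize}
Since $0\le y\le1$, Lemma \ref{lem:ineq} gives
\[
e^j\int_{J\times\Omega_\delta\times B_R}\one_{\{f\le e^{-j}\}}\,\cG(f,f)\le CR^{d+2}\delta^{-1}.
\]
Summing over integers $R$ and $j$ with the weights $e^{-R}(1+j)^{-2}$, we get $\int_{J\times\Omega_\delta}I[f]\le C/\delta$. Apply Markov's inequality with $\delta=e^{-L/2}$.
\end{proof}

\subsection{An averaging lemma}

Let $\zeta_h=h^{-d}\zeta(\cdot/h)$ be a mollifier in $x$, with $\zeta$ smooth, even, non-negative and supported in $B_1$. The following is a simple case of the averaging lemmas of \cite{DLM}. We include a direct proof.

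\begin{lemma}\label{lem:avg}
Let $|u|\le1$ be supported in a ball of radius $R_1$ of $\R\times\R^d\times\R^d$. Suppose that $|\int u\,\cT\varphi|\le C_0\|\varphi\|_*$ for all test functions $\varphi$. Then $\bar u=\int u\,dv$ satisfies
\[
\|\bar u-\bar u*\zeta_h\|_{L^1_{t,x}}\le Ch^{1/7}\qquad(0<h\le1),
\]
where $C$ depends only on $d$, $C_0$ and the ball.
\end{lemma}

\begin{proof}
Let $\Delta_h=\zeta_{h/2}-\zeta_h$. It suffices to bound $\|\bar u*\Delta_h\|_{L^1}$ by $Ch^{1/7}$ and to sum over $h,h/2,\dots$

Let $\psi_0(t,x)$ be smooth, bounded by $1$ and supported in a fixed bounded set, and put $\psi=\psi_0*\Delta_h$. For $h\le\delta\le1$ define
\[
\varphi(t,x,v)=\int_0^\delta\Big(1-\frac s\delta\Big)\psi(t+s,x+sv)\,ds,\qquad
A(t,x,v)=\frac1\delta\int_0^\delta\psi(t+s,x+sv)\,ds .
\]
Then $\psi=A-\cT\varphi$ and $\|\varphi\|_*\le C\delta^3h^{-2}$. We may multiply $\varphi$ by a fixed cutoff in $v$ without changing it near the support of $u$.

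In the Fourier variables $(\omega,\xi)$ dual to $(t,x)$, $A$ is obtained from $\psi$ by a multiplier of modulus at most $\min(1,2\delta^{-1}|\omega+v\cdot\xi|^{-1})$. The integral of its square over a bounded set of velocities is at most $C/(\delta|\xi|)$. Moreover $|\widehat{\Delta_h}(\xi)|^2\le Ch|\xi|$. So the $L^2$ norm of $A$ on the support of $u$ is at most $C(h/\delta)^{1/2}$, and
\[
\Big|\int(\bar u*\Delta_h)\,\psi_0\Big|=\Big|\int u\,\psi\Big|\le C\big((h/\delta)^{1/2}+\delta^3h^{-2}\big).
\]
Choose $\delta=h^{5/7}$.
\end{proof}

\subsection{Transport of a measurable lower bound}\label{ss:transport}

We abbreviate $\Lambda_0[f(t,x,\cdot)]$ to $\Lambda_0[f]$.

\begin{prop}\label{prop:transport}
Let $T\le2$. Let $D=B(x_0,r)$, and let $U\subset\Omega$ be star-shaped with respect to $2D=B(x_0,2r)$. Let $J=(s_0,s_0+\eps)$, with $s_0\ge\eps$ and $s_0+2\eps<T$. Suppose that $\Lambda_0[f]\le\lambda_0$ on a measurable set $G\subset J\times D$ with $|G|\ge\mu>0$. Then for all $\lambda>0$
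\[
\big|\{(t,x)\in(s_0+2\eps,T)\times U:\ \Lambda_0[f]>\lambda\}\big|\le C(\lambda_0/\lambda)^a ,
\]
where $C$ depends on $\eps,\mu,D,U$ and on the data of Theorem \ref{th:main}, but not on $\lambda_0$.
\end{prop}

\begin{proof}
Let $L\ge2$ and $h=(\lambda_0/L)^{7\alpha/15}$. We may assume that $L/\lambda_0$ is so large that $h<\min(1,r/2)$. Put $R=1+\operatorname{diam}(\Omega)/\eps$. We use the admissible function
\[
\beta(z)=\frac1L\log\frac{1+e^Lz}{1+z},\qquad\text{for which}\quad m\le\frac1L,\qquad y=\frac1L\log\frac{1+f}{e^{-L}+f}.
\]
Thus $y\le L^{-1}\log(1+1/f)$, and $y\ge1/2$ wherever $f<e^{-L}$.

\textbf{Step 1: smoothing the good set.} Let $0\le\chi_0\le\chi_1\le1$ be fixed test functions supported in $(s_0-\eps,s_0+2\eps)\times2D\times B_{2R}$. We take $\chi_0=1$ on $J\times\frac32D\times B_R$ and $\chi_1=1$ on the support of $\chi_0$.

For any test function $\varphi$, apply Lemma \ref{lem:ineq} to the non-negative functions $\|\varphi\|_\infty\chi_1\pm\chi_0\varphi$. This gives $|\int y\,\cT(\chi_0\varphi)|\le C\|\varphi\|_*$. Hence $u=\chi_0y$ satisfies the hypothesis of Lemma \ref{lem:avg}, uniformly in $L$. By \eqref{conseq} we have $\bar u\le C\lambda_0/L$ on $G$.

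Let $G_s$ be the section of $G$ at time $s$, and $g_s=\one_{G_s}*\zeta_h$. This function is compactly supported in $\frac32D$, and
\begin{equation}\label{early}
\int_J\int\bar u(s,x)\,g_s(x)\,dx\,ds=\int_G\bar u*\zeta_h\le C\Big(\frac{\lambda_0}L+h^{1/7}\Big).
\end{equation}

\textbf{Step 2: free transport.} Let $\chi\in C_c^\infty(U)$ satisfy $0\le\chi\le1$, $\chi=1$ on $U_h$ and $\|\chi\|_{C^2}\le Ch^{-2}$. For $s\in J$ and $t\in(s_0+2\eps,T)$ define
\[
\varphi(s',x,v)=g_s\big(x-(s'-s)v\big)\,\chi\big(x+(t-s')v\big),\qquad s\le s'\le t .
\]
Then $\cT\varphi=0$ and $\|\varphi\|_*\le Ch^{-2}$. Where $\varphi\ne0$, the point $x$ lies on a segment joining $\operatorname{supp}g_s$ to $\operatorname{supp}\chi$, and $|v|\le R-1$. So $\varphi$ is supported in a compact subset of $U\times B_R$.

Multiply $\varphi$ by time cutoffs converging to $\one_{(s,t)}$ and apply Lemma \ref{lem:ineq}. If $s$ and $t$ are Lebesgue points of $s'\mapsto y(s')\in L^1(\Omega\times B_R)$, we obtain
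\[
\int y(t,x,v)\,g_s(x-(t-s)v)\,\chi(x)\,dx\,dv\le\int\bar u(s,x)\,g_s(x)\,dx+CL^{-\alpha}h^{-2}.
\]
Set $W(x,v)=\int_Jg_s(x-(t-s)v)\,ds$. Integrating over $s\in J$ and using \eqref{early} and $\lambda_0\ge1$, we find for almost every $t$
\begin{equation}\label{late}
\int_{U_h}\int y(t,x,v)\,W(x,v)\,dv\,dx\le C\Big(\frac{\lambda_0}L+h^{1/7}+L^{-\alpha}h^{-2}\Big)\le C\Big(\frac{\lambda_0}L\Big)^a .
\end{equation}

\textbf{Step 3: conclusion.} For $x\in U$, the function $W(x,\cdot)$ is supported in $B_R$ and takes values in $[0,1]$. Moreover
\[
\int W\,dv=\int_J|G_s|\,(t-s)^{-d}ds\ge2^{-d}\mu=:2\mu' .
\]
If $|\{v\in B_R:f(t,x,v)\ge e^{-L}\}|<\mu'$, then $\int yW\,dv\ge\mu'/2$. By \eqref{late} and $|U\setminus U_h|\le Ch$, this happens only on a set of $x\in U$ of measure at most $C(\lambda_0/L)^a$.

By Corollary \ref{cor:I}, $I[f]\le e^L$ outside a set of measure $Ce^{-L/2}\le C(\lambda_0/L)^a$. At all other points, Proposition \ref{prop:velocity} gives $\Lambda_0[f]\le C_2L$. Take $L=\lambda/C_2$; when $\lambda/\lambda_0$ is bounded the statement is trivial.
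\end{proof}

\subsection{Proof of Theorem \ref{th:main}}\label{ss:proof}

Let $\Lambda(t,x)$ be the least $\lambda\ge1$ for which \eqref{LB} holds, and $+\infty$ if there is none. Fix $t_1$ and put $\tau=\min(t_1,1)$, $t_0=t_1-\tau$.

\textbf{Step 1: a first set.} By \eqref{phys} we can choose $R_0,\ell,\ell'$, depending only on $K$, $d$ and $|\Omega|$, so that each of the sets $\{|v|\ge R_0\}$, $\{|v|<R_0,\ f<\ell\}$ and $\{f>\ell'\}$ carries mass at most $1/(4K)$. Then $\{|v|<R_0,\ f\ge\ell\}$ has measure at least $1/(4K\ell')$. So there are $\mu_1,c_1>0$ such that, for almost every $t$,
\begin{equation}\label{seed}
\big|\big\{x\in\Omega:\ |\{v\in B_{R_0}:f\ge\ell\}|\ge\mu_1\big\}\big|\ge c_1 .
\end{equation}

\textbf{Step 2: geometry.} Choose pairs $(U_i,D_i)$, $1\le i\le N$, with $U_i\subset\Omega$ star-shaped with respect to $2D_i$, such that
\[
\bigcup_iU_i=\Omega,\qquad \bigcup_iD_i\ \text{ is connected},\qquad \Big|\Omega\setminus\bigcup_iD_i\Big|\le\frac{c_1}2 .
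\]
To do so, start from a finite decomposition of $\Omega$ into star-shaped sets. Then add finitely many pairs $(2D,D)$ whose balls $D$ cover a large compact connected subset of $\Omega$. Put $\eps=1/(2N+2)$ and $J_l=((2l+1)\eps,(2l+2)\eps)$.

Apply Corollary \ref{cor:I} with $L=C\log(2/\tau)$, where $C$ is so large that $e^{-L}\le\ell$ and the exceptional set has measure at most $\tau\eps c_1/4$. By \eqref{seed} and Proposition \ref{prop:velocity}, there is an index $i_0$ such that
\begin{equation}\label{seed2}
\Lambda_0[f]\le C\log\frac2\tau\quad\text{on a subset of }(t_0+\tau J_0)\times D_{i_0}\text{ of measure at least }\frac{\tau\eps c_1}{4N}.
\end{equation}

\textbf{Step 3: rescaling.} For $0<s<T':=\min(2,(T-t_0)/\tau)$, let
\[
\tilde f(s,x,V)=\tau^{1-\gamma-d}f(t_0+\tau s,x,V/\tau).
\]
Note that $T'>1$. The function $\tilde f$ is a renormalized supersolution for the same kernel. Since $\gamma\le1$,
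\[
\int\tilde f\,\jb V^2dx\,dV=\tau^{1-\gamma}\int f\,\jb{\tau v}^2dx\,dv\le K .
\]
Moreover, with $\varpi=d+p(d+\gamma-1)\in(0,2d)$,
\begin{equation}\label{scale}
\int\big(e^{-\lambda\jb V^2}/\tilde f\big)^pdV=\tau^{\varpi}\int\big(e^{-\lambda\tau^2(\tau^{-2}+|v|^2)}/f\big)^pdv .
\end{equation}
Set $\lambda_0=\tau^{-2}\log(2/\tau)$. By \eqref{seed2} and \eqref{scale}, $\Lambda_0[\tilde f]\le C\lambda_0$ on a subset of $J_0\times D_{i_0}$ of measure at least $\eps c_1/(4N)$.

\textbf{Step 4: a finite chain.} Suppose that $\Lambda_0[\tilde f]\le C\lambda_0$ on a subset of $J_l\times D_i$ whose measure is bounded below, with $l\le N-2$. If $D_i\cap D_j\ne\emptyset$, Proposition \ref{prop:transport} gives the same bound, with a larger constant, on half of $J_{l+1}\times(D_i\cap D_j)$. Consequently, for each $j$ there are $l\le N-1$ and a set $G$ such that
\begin{equation}\label{Gj}
G\subset J_l\times D_j,\qquad |G|\ge c,\qquad \Lambda_0[\tilde f]\le C\lambda_0\ \text{ on }G .
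\end{equation}
Since $(2l+3)\eps<1$, one more application of Proposition \ref{prop:transport} and a sum over $j$ give
\[
\big|\{(s,x)\in(1,T')\times\Omega:\ \Lambda_0[\tilde f]>\lambda\lambda_0\}\big|\le C\lambda^{-a}.
\]
For $t_1<t<t_1+\tau$ we have $w(t,v)\ge\frac18\log(2/\tau)(\tau^{-2}+|v|^2)$. Hence \eqref{scale}, in which the factor $\tau^{-\varpi}$ is absorbed by $e^{-Cw}$, shows that
\begin{equation}\label{back}
\Lambda(t_0+\tau s,x)\le C\big(1+\Lambda_0[\tilde f(s,x,\cdot)]/\lambda_0\big),\qquad 1<s<T' .
\end{equation}
This proves \eqref{tail}. In particular $\Lambda$ is finite almost everywhere, and \eqref{LB} holds. \qed

\section{The cutoff case: proof of Theorem \ref{th:cutoff}}\label{sec:cutoff}

With cutoff we can integrate along individual characteristics, and no smoothing is needed. We keep the notation of Section \ref{ss:proof}. Fix $j$, take $G\subset J_l\times D_j$ as in \eqref{Gj}, and put $R=1+\operatorname{diam}(\Omega)/\eps$. By \eqref{conseq},
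\[
Q^+(\tilde f,\tilde f)\ge q_0:=e^{-C\lambda_0}\quad\text{on }G\times B_R,
\]
and we may assume $q_0\le1/2$.

Let $u=\beta(\tilde f)$ with $\beta(z)=z/(1+z)$. Then $\tilde f\dot\beta(\tilde f)\le u$ and $\dot\beta(\tilde f)=(1-u)^2\ge1-2u$. So \eqref{ren} gives, in the sense of distributions,
\[
\cT u+(1+\cL[\tilde f])\,u\ge q_0\one_{G\times B_R}.
\]
As $u$ is bounded and $\cL[\tilde f]\in L^1_{loc}$, this inequality can be integrated along almost every characteristic. Segments from $D_j$ to $U_j$ stay in $\Omega$. Extending $\tilde f$ by zero outside $\Omega$, we get for almost every $(t,x,v)\in(1,T')\times U_j\times B_R$
\[
\tilde f(t,x,v)\ge q_0\,e^{-2-\mathcal N(t,x,v)}\,W_0(t,x,v),
\]
where
\[
\mathcal N=\int_0^t\cL[\tilde f](s,x-(t-s)v,v)\,ds,\qquad W_0=\int_{J_l}\one_G(s,x-(t-s)v)\,ds .
\]

As a function of $v$, $W_0$ is at most $1$, is supported in $B_R$, and has integral at least $2^{-d}|G|$. Hence $W_0\ge c$ on a set of measure at least $2\mu''$, for some constants $c,\mu''>0$. Put $P(t,x)=\int_{B_R}\mathcal N\,dv$. Then $\mathcal N\le P/\mu''$ outside a subset of $B_R$ of measure $\mu''$. Therefore
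\begin{equation}\label{pot}
\big|\{v\in B_R:\ \tilde f(t,x,v)\ge e^{-C(\lambda_0+P(t,x))}\}\big|\ge\mu'' .
\end{equation}
Proposition \ref{prop:velocity} and \eqref{back} now give
\[
\Lambda\le C\big(1+P+\log^+I[\tilde f]\big).
\]
By Corollary \ref{cor:I}, $\log^+I[\tilde f]$ is bounded in every $L^q$, $q<\infty$. By \eqref{ball}, $\|P(t)\|_{L^1_x}\le C$. This proves (i) for $q=1$.

Let now $\gamma\ge0$ and $\tilde m=\int\jb v^\gamma\tilde f\,dv$. Then $\cL[\tilde f]\le C\tilde m$ for $v\in B_R$, and so
\[
P(t,x)\le C\int_0^t(t-s)^{-d}\int_{B(x,R(t-s))}\tilde m(s,x')\,dx'\,ds .
\]
Young's inequality gives, for $1\le r\le q\le\infty$,
\[
\|P(t)\|_{L^q}\le C\int_0^t(t-s)^{-d(\frac1r-\frac1q)}\|\tilde m(s)\|_{L^r}\,ds .
\]
Taking $r=1$ and $q<d/(d-1)$ completes the proof of (i).

For (ii), note that $\tilde m\le\int\jb v^\gamma f\,dv$. Taking $r>d$ and $q=\infty$ shows that $P\le C$. Then \eqref{pot} gives $\int f\,dv\ge\int\tilde f\,dV\ge e^{-C\lambda_0}$, which is the claim. \qed

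\section{Optimality: proof of Theorem \ref{th:opt}}\label{sec:opt}

In this section $d=3$ and $B=|v-v_*|$ on the whole sphere. So $Q^+$ is symmetric and $\cL[g]=4\pi|\cdot|*g$. If $g$ is a Maxwellian, then $Q^+(g,g)=g\,\cL[g]$.

Given $f_0\ge0$, we call $F\ge0$ a \emph{barrier} on $[0,T_0]$ if
\begin{equation}\label{barrier}
f_0(x-tv,v)+\int_0^tQ^+(F,F)(s,x-(t-s)v,v)\,ds\le F(t,x,v).
\end{equation}
We use the following classical fact \cite{KS}; see also \cite[Chapter 5]{CIP}. If $f_0$ is continuous and has a barrier $F\le Ce^{-c|v|^2}$, then \eqref{BE} has a mild solution on $[0,T_0]$. This solution is unique among those with a Gaussian upper bound, it is continuous, and $0\le f\le F$.

\subsection{Sharpness of the rate}

Fix a small $t>0$. Let $\lambda=\frac13\log(1/t)$ and $D(x)=\operatorname{dist}(x,B_{1/10})$. For $0\le s\le t$ put
\[
F(s,x,v)=\exp\Big(\lambda\Big(1+\frac st\Big)-\lambda\Big(1-\frac s{2t}\Big)|v|^2-\frac{\lambda D(x)^2}{2(t+s)^2}\Big).
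\]
Then $F(0)\ge f_0$. Since $D$ is $1$-Lipschitz,
\[
\cT\log F\ge\frac\lambda t+\frac{\lambda|v|^2}{2t}+\frac{\lambda D^2}{(t+s)^3}-\frac{\lambda D|v|}{(t+s)^2}\ge\frac{\lambda\jb v^2}{4t}.
\]
On the other hand $Q^+(F,F)=F\cL[F]\le Ct^{-2/3}\jb vF$. For small $t$ we thus have $\cT F\ge Q^+(F,F)$, and $F$ is a barrier. Hence
\[
f(t,x,v)\le\exp\Big(2\lambda-\frac{\lambda|v|^2}2-\frac{\lambda D(x)^2}{8t^2}\Big),
\]
which gives (i). \qed

\subsection{Instantaneous loss of the pointwise lower bound}

We superpose on a Maxwellian a sequence of thin, dense and fast jets. A slow particle travelling inside a jet is almost surely hit, and few collisions produce a slow particle in return. Scattered particles leave the jet at once, so no cascade develops. Thin tubes acting through the loss term were used by Chen and Holmer \cite{CH}, and for hard spheres by Chen, Guo, Shen and Zhang \cite{CGSZ}, to prove ill-posedness in Sobolev spaces.

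\textbf{Step 1: estimates on the gain operator.} For $0\le t\le1$ let $M_t(v)=e^{-(2-t)\jb v^2}$, so that $\partial_tM_t=\jb v^2M_t$. For a function $\omega\ge0$, let $[\omega]$ be the supremum of its surface integrals over all flat discs of radius $1$ in $\R^3$. Averaging over the discs centred at $u$ gives
\begin{equation}\label{disc}
\int_{B(u,1)}\frac{\omega(v)}{|v-u|}\,dv\le C[\omega].
\end{equation}
Carleman's representation reads
\[
Q^+(g,h)(v)=4\int\frac{g(v')}{|v-v'|}\int_{E}h(v'_*)\,dA(v'_*)\,dv',
\]
where $E$ is the plane through $v$ orthogonal to $v'-v$. It follows that
\begin{equation}\label{g1}
Q^+(g,M_t\omega)(v)\le C[\omega]\int\frac{g(v')}{|v-v'|}\,dv',\qquad \cL[M_t\omega]\le C[\omega]\jb v .
\end{equation}

Next, $M_t(v')M_t(v'_*)=M_t(v)M_t(v_*)$, and $v_*=v'_*+v'-v$ stays at distance at least $|v'-v|-|v|$ from the origin when $v'_*\in E$. Hence
\begin{equation}\label{g2}
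Q^+(g,M_t\omega)(v)\le C[\omega]M_t(v)\int\frac{g(v')}{M_t(v')}\,\frac{e^{-(|v'-v|-|v|)_+^2}}{|v-v'|}\,dv'.
\end{equation}
Covering $\R^3$ by unit balls and using \eqref{disc}, we deduce
\begin{equation}\label{g3}
Q^+(M_t\omega_1,M_t\omega_2)\le C[\omega_1][\omega_2]\jb v^2M_t .
\end{equation}

We write $x=(x_1,x^\perp)$ and $v=(v_1,v^\perp)$. We shall also use that, for $z\in\T^2$, $\xi\in\R^2$ and $r\le1$,
\begin{equation}\label{line}
\int_0^1e^{-\operatorname{dist}(z+s\xi,0)/r}ds\le C\min\Big(1,r+\frac r{|\xi|}\Big)\le Cr^{1/4}\big(1+|\xi|^{-1/4}\big).
\end{equation}
To see this, keep only a coordinate in which $|\xi_i|\ge|\xi|/\sqrt2$.

\textbf{Step 2: the jets.} Fix a dense sequence $(z_k,\bar v_k)_{k\ge1}$ in $\T^2\times\R^3$ and a small $\delta>0$. At stage $k$ we choose, in this order, a large speed $V_k\ge4$, a large amplitude $A_k$ and a small radius $r_k\le4^{-k}$. Below, $C_k$ denotes constants that depend only on the stages before $k$. Constants $C_k'$ may also depend on $\bar v_k,V_k,A_k$, but not on $r_k$. Each stage involves finitely many requirements. Set
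\[
u_k=\bar v_k+V_ke_1,\qquad \xi_k(v)=\frac{v-u_k}{r_k},\qquad D_k(t,x)=\operatorname{dist}\big(x^\perp,z_k+t\bar v_k^\perp\big),
\]
\[
\cJ_k=A_kr_k^{-3}e^{-D_k/r_k}M_t(\xi_k)^2,\qquad \omega_k(v)=r_k^{1/8}\,\frac{1+|v^\perp-\bar v_k^\perp|^{-1/4}}{|v-u_k|}.
\]
We take $V_k$ so large that $|u_k-\bar v_l|\ge2$ for all $l\le k$.

Every plane contains a direction orthogonal to $e_1$. So on any unit disc $|v^\perp-\bar v_k^\perp|^{-1/4}$ is bounded in $L^3$, while $|v-u_k|^{-1}$ is bounded in $L^{3/2}$. Thus $[\omega_k]\le Cr_k^{1/8}$, and we require $[\omega_k]\le2^{-k}\delta$. Direct computation gives
\begin{equation}\label{jet}
\cJ_k\le C_k'M_t(v)\,e^{-D_k/r_k}\,r_k^{-3}e^{-|\xi_k|^2},\qquad \cL[\cJ_k]\le CA_ke^{-D_k/r_k}\big(r_k+|v-u_k|\big).
\end{equation}
If $A_kr_k$ is small, then $\cL[\cJ_k]\le\jb{\xi_k}$. Also $|\cT D_k|\le r_k|\xi_k|$. Therefore
\begin{equation}\label{self}
Q^+(\cJ_k,\cJ_k)\le\jb{\xi_k}\cJ_k\le\big(2\jb{\xi_k}^2-|\xi_k|\big)\cJ_k\le\cT\cJ_k .
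\end{equation}

\textbf{Step 3: a barrier.} Define
\[
H_k=M_t\Big(\delta+\sum_{l\ge1}\omega_l\Big)+\sum_{l<k}\cJ_l,\qquad F=H_1+\sum_{k\ge1}\cJ_k,\qquad f_0=\delta M_0+\sum_{k\ge1}\cJ_k(0).
\]
By \eqref{jet}, $H_k\le M_t\tilde\omega_k$ for a function $\tilde\omega_k(v)$ with $[\tilde\omega_k]\le C_k$. With $\cS_k=2Q^+(\cJ_k,H_k)$,
\[
Q^+(F,F)=Q^+(H_1,H_1)+\sum_k\big(Q^+(\cJ_k,\cJ_k)+\cS_k\big).
\]
By \eqref{g3}, $Q^+(H_1,H_1)\le C\delta^2\jb v^2M_t\le\delta\,\partial_tM_t$ if $\delta$ is small. By \eqref{g2}, \eqref{jet} and Newton's theorem on radial potentials,
\[
\cS_k\le C_k'M_t(v)\,e^{-D_k/r_k}|v-u_k|^{-1}.
\]
Using \eqref{line} and $M_s\le M_t$ for $s\le t$, we get for $r_k$ small
\begin{equation}\label{scatter}
\int_0^t\cS_k(s,x-(t-s)v,v)\,ds\le C_k'r_k^{1/8}M_t\,\omega_k\le M_t\,\omega_k .
\end{equation}
Together with \eqref{self}, this shows that $F$ satisfies \eqref{barrier}.

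The same computation applies to the functions $f_0^n$ and $F_n$ obtained by keeping only the first $n$ terms of each sum. For them, the left-hand side of \eqref{barrier} is at most $F_n$, so it is again a barrier. By \eqref{g3} it has a Gaussian upper bound. We thus obtain continuous mild solutions $f^n\le F$ on $[0,1]$ with data $f_0^n$.

By \eqref{jet}, for $r_k$ small,
\[
\sup_t\Big\|\int\cJ_ke^{|v|^2/2}dv\Big\|_{L^k_x}\le C_k'r_k^{2/k}\le2^{-k},\qquad \|\cJ_k(0)\|_{L^{3/2}_{x,v}}\le C_k'r_k^{1/3}\le2^{-k}.
\]
So $F$ satisfies \eqref{Lq}, and $f_0$ has finite mass, energy and entropy.

Each $f^n$ lies between two Gaussians. It therefore conserves mass and energy and satisfies the entropy identity, with bounds uniform in $n$. We apply the weak stability theorem of DiPerna and Lions \cite{DL1,DL2}, which holds in the torus with the same proof. A subsequence of $f^n$ converges, weakly in $L^1$ for every $t\in[0,1]$, to a renormalized solution $f$ with datum $f_0$. This solution satisfies \eqref{phys} and $f\le F$, hence \eqref{Lq}.

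\textbf{Step 4: a large collision frequency inside the jets.} Fix $k\le n$ and a point $(s,x)$ with $D_k(s,x)\le2r_k$. For $v'\in B(u_k,r_k)$, dropping the gain term gives
\[
f^n(s,x,v')\ge cA_kr_k^{-3}\exp\Big(-\int_0^s\cL[F](s',x-(s-s')v',v')\,ds'\Big).
\]
Here $\cL[H_k+\cJ_k](v')\le C_k\jb{u_k}$. For $l>k$, \eqref{jet} and \eqref{line} show that the contribution of $\cJ_l$ to the exponent has mean at most $C_l'r_l^{1/4}$ over $v'\in B(u_k,r_k)$. We require this to be at most $2^{-l}$. By Jensen's inequality,
\[
\int_{B(u_k,r_k)}f^n(s,x,v')\,dv'\ge cA_ke^{-C_k\jb{u_k}} .
\]
Choosing $A_k$ large, we obtain
\begin{equation}\label{freq}
\cL[f^n](s,x,v)\ge V_k^2\qquad\text{if }D_k(s,x)\le2r_k\text{ and }v\in B(\bar v_k,1).
\end{equation}

\textbf{Step 5: a small gain term.} Let $v\in B(\bar v_k,1)$ and $g=\min(f^n,\cJ_k)$. Then $f^n\le H_k+g+\sum_{l>k}\cJ_l$, and so
\[
Q^+(f^n,f^n)\le Q^+(H_k,H_k)+2Q^+(g,H_k)+\sum_{l\ge k}Q^+(\cJ_l,\cJ_l)+\sum_{l>k}\cS_l .
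\]
The first term is at most $C_k$ by \eqref{g3}. For $l\ge k$ we have $|v-u_l|\ge1$, and we require $r_l$ to be so small that $\jb{\xi_l}\cJ_l\le2^{-l}$ in that region. By \eqref{self} the third term is then at most $1$. We also get $f_0^n(\cdot,v)\le C_k$.

For the second term we use \eqref{g1} and split the integral at $|v-v'|=V_k/2$:
\[
Q^+(g,H_k)\le C_k\Big(\frac{4}{V_k^2}\int|v-v'|f^n(v')\,dv'+\int_{|v'-v|<V_k/2}\frac{\cJ_k(v')}{|v-v'|}\,dv'\Big).
\]
In the last integral $|v'-u_k|\ge1$, so it is at most $1$ for $r_k$ small. Combining these bounds with \eqref{freq}, we find
\begin{equation}\label{gain}
Q^+(f^n,f^n)\le C_kV_k^{-2}\cL[f^n]+\sum_{l>k}\cS_l\qquad\text{if }D_k\le2r_k\text{ and }v\in B(\bar v_k,1).
\end{equation}

\textbf{Step 6: conclusion.} Let $0<t\le1$, $D_k(t,x)\le r_k$ and $|v-\bar v_k|\le r_k$. The backward characteristic from $(t,x,v)$ stays in $\{D_k\le2r_k\}$. Duhamel's formula together with \eqref{freq}, \eqref{gain} and \eqref{scatter} gives
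\[
f^n(t,x,v)\le C_ke^{-tV_k^2}+C_kV_k^{-2}+\sum_{l>k}\omega_l(v).
\]
The constant $C_k$ is known before $V_k$ is chosen, so we may require $V_k^2\ge2^kC_k$. We also require, at stage $l$, that the mean of $\omega_l$ over $B(\bar v_k,r_k)$ be at most $2^{-l}$ for every $k<l$. Then
\[
\frac1{|B_{r_k}|}\int_{B(\bar v_k,r_k)}f^n(t,x,v)\,dv\le\frac{3\cdot2^{-k}}t\qquad\text{whenever }D_k(t,x)\le r_k .
\]
This inequality passes to the weak limit $f(t)$, for almost every such $x$.

For fixed $t$, the points $(z_k+t\bar v_k^\perp,\bar v_k)$ are dense in $\T^2\times\R^3$, and $r_k\to0$. So for infinitely many $k$, a given non-empty open set $O$ contains a set of the form
\[
\{x_1\in\text{an interval},\ D_k(t,x)\le r_k\}\times B(\bar v_k,r_k).
\]
It follows that $\operatorname{ess\,inf}_Of(t)=0$, which proves (ii). \qed

\begin{thebibliography}{99}

\bibitem{ADVW} {\sc Alexandre, R., Desvillettes, L., Villani, C., and Wennberg, B.} Entropy dissipation and long-range interactions. {\em Arch. Ration. Mech. Anal. 152} (2000), 327--355.

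\bibitem{AV} {\sc Alexandre, R., and Villani, C.} On the Boltzmann equation for long-range interactions. {\em Comm. Pure Appl. Math. 55} (2002), 30--70.

\bibitem{Br1} {\sc Briant, M.} Instantaneous filling of the vacuum for the full Boltzmann equation in convex domains. {\em Arch. Ration. Mech. Anal. 218} (2015), 985--1041.

\bibitem{Br2} {\sc Briant, M.} Instantaneous exponential lower bound for solutions to the Boltzmann equation with Maxwellian diffusion boundary conditions. {\em Kinet. Relat. Models 8} (2015), 281--308. arXiv:1410.6182.

\bibitem{Ca} {\sc Carleman, T.} Sur la th\'eorie de l'\'equation int\'egrodiff\'erentielle de Boltzmann. {\em Acta Math. 60} (1933), 91--146.

\bibitem{CIP} {\sc Cercignani, C., Illner, R., and Pulvirenti, M.} {\em The mathematical theory of dilute gases}. Springer, 1994.

\bibitem{CGSZ} {\sc Chen, X., Guo, Y., Shen, S., and Zhang, Z.} Sharp $H^s_x$ ill-posedness of the hard-sphere Boltzmann equation. arXiv:2606.01331.

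\bibitem{CH} {\sc Chen, X., and Holmer, J.} Well/ill-posedness bifurcation for the Boltzmann equation with constant collision kernel. {\em Ann. PDE 10} (2024).

\bibitem{DV} {\sc Desvillettes, L., and Villani, C.} On the trend to global equilibrium for spatially inhomogeneous kinetic systems: the Boltzmann equation. {\em Invent. Math. 159} (2005), 245--316.

\bibitem{DL1} {\sc DiPerna, R.~J., and Lions, P.-L.} On the Cauchy problem for Boltzmann equations: global existence and weak stability. {\em Ann. of Math. 130} (1989), 321--366.

\bibitem{DL2} {\sc DiPerna, R.~J., and Lions, P.-L.} Global solutions of Boltzmann's equation and the entropy inequality. {\em Arch. Ration. Mech. Anal. 114} (1991), 47--55.

\bibitem{DLM} {\sc DiPerna, R.~J., Lions, P.-L., and Meyer, Y.} $L^p$ regularity of velocity averages. {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 8} (1991), 271--287.

\bibitem{HST} {\sc Henderson, C., Snelson, S., and Tarfulea, A.} Self-generating lower bounds and continuation for the Boltzmann equation. {\em Calc. Var. Partial Differential Equations 59} (2020). arXiv:2005.13668.

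\bibitem{IMS} {\sc Imbert, C., Mouhot, C., and Silvestre, L.} Gaussian lower bounds for the Boltzmann equation without cutoff. {\em SIAM J. Math. Anal. 52} (2020), 2930--2944.

\bibitem{JSWZZ} {\sc Jiang, N., Shao, F., Wei, D., Zhang, Z., and Zhou, K.} On blow-up for the cut-off Boltzmann equation with very hard potentials. arXiv:2611.02970.

\bibitem{KS} {\sc Kaniel, S., and Shinbrot, M.} The Boltzmann equation. I. Uniqueness and local existence. {\em Comm. Math. Phys. 58} (1978), 65--84.

\bibitem{Lee} {\sc Lee, D.} Constructive trend to equilibrium for low-regularity Boltzmann and BGK equations. arXiv:2611.23902.

\bibitem{Li} {\sc Lions, P.-L.} Compactness in Boltzmann's equation via Fourier integral operators and applications. I, II. {\em J. Math. Kyoto Univ. 34} (1994), 391--427, 429--461.

\bibitem{Ma} {\sc Maz'ya, V.} {\em Sobolev spaces}, 2nd ed. Springer, 2011.

\bibitem{Mi} {\sc Mischler, S.} Kinetic equations with Maxwell boundary conditions. {\em Ann. Sci. \'Ec. Norm. Sup\'er. 43} (2010), 719--760.

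\bibitem{Mos} {\sc Moser, J.} A Harnack inequality for parabolic differential equations. {\em Comm. Pure Appl. Math. 17} (1964), 101--134.

\bibitem{Mo} {\sc Mouhot, C.} Quantitative lower bounds for the full Boltzmann equation. I. Periodic boundary conditions. {\em Comm. Partial Differential Equations 30} (2005), 881--917.

\bibitem{PW} {\sc Pulvirenti, A., and Wennberg, B.} A Maxwellian lower bound for solutions to the Boltzmann equation. {\em Comm. Math. Phys. 183} (1997), 145--160.

\bibitem{Su} {\sc Su, J.-K.} Quantitative lower bound for solutions to the Boltzmann equation in non-convex domains. arXiv:2505.03396.

\end{thebibliography}

\end{document}
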